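\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\e}{{\mathfrak e}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
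\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Cusps of Lagrangian fibrations]
{Cusps of Lagrangian fibrations of holomorphic-symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:X\rightarrow\PP^n$, $n\geq 2$, be a Lagrangian fibration of a projective irreducible holomorphic symplectic manifold of arbitrary deformation type. Assume that $f$ is semistable in co-dimension one. We prove that $f$ has exactly $24(n+1)$ additive fibers over a general plane, each counted with a positive integer multiplicity. An ordinary cusp has multiplicity one. The count is a special case of a formula, valid for all families of abelian varieties over a surface which are semistable in co-dimension one, for the failure of Mumford's relation among the Chern classes of the Hodge bundle. When the additive fibers over the plane have unipotent rank one, we deduce that the degree and the class of the discriminant curve add up to at most $12(n+1)$. Equality holds for fibrations with only nodes and cusps, and it yields a formula relating the degree of the discriminant to the second Betti number of $X$.
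\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A simply connected compact K\"ahler manifold $X$ is {\em irreducible holomorphic symplectic}, if its holomorphic $2$-forms are the multiples of one symplectic form $\sigma$. Let $X$ be such a manifold, projective of dimension $2n\geq 4$. A {\em Lagrangian fibration} of $X$ is a surjective morphism $f:X\rightarrow \PP^n$ with connected Lagrangian fibers. Nothing is lost by taking the base to be a projective space \cite{openai-base,liu}. Every deformation class with $b_2\geq 5$ contains a Lagrangian fibration, by the recent solution of the SYZ conjecture \cite{engel-mauri,openai-syz}.

The flows of the vector fields $\sigma^{-1}(f^*\theta)$, where $\theta$ is a local $1$-form on the base, generate a smooth separated commutative group scheme $G\rightarrow\PP^n$ with connected fibers. It acts algebraically on $X$, and
\begin{equation}
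\label{eq-lie-algebra}
\Lie(G)\cong\Omega^1_{\PP^n}.
\end{equation}
In this generality the construction is due to de Cataldo, Kim, and Schnell \cite[Theorem A]{dCKS}. Each fiber $G_b$ is an extension of an abelian variety by the product of a torus and a vector group. The dimensions of the latter two are the {\em toric rank} and the {\em unipotent rank} $u(b)$. The {\em discriminant} $\Delta\subset\PP^n$ is the reduced hypersurface over which $G_b$ is not an abelian variety.

\begin{defi}
The fiber over $b$ is {\em semistable}, if $u(b)=0$, and {\em additive} otherwise. The fibration is {\em semistable in co-dimension one}, if the additive fibers lie over a closed subset of co-dimension at least two.
\end{defi}

An elliptic $K3$ surface has $24$ singular fibers, counted with multiplicities. The following is a counterpart in higher dimension. It does not involve the deformation type of $X$, nor the polarization type of the fibers.

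\begin{thm}
\label{thm-main}
Assume that $f$ is semistable in co-dimension one and let $S\subset\PP^n$ be a general plane. Each additive fiber over a point $p$ of $S$ has a multiplicity $c(p)$, which is a positive integer determined by the germ of $G_{|S}$ at $p$, and
\[
\sum_{p\in S}c(p)\ =\ 24(n+1).
\]
In particular, the co-dimension two part of the locus of additive fibers has degree at most $24(n+1)$.
\end{thm}

No restriction is placed on the fibers in co-dimension two. Theorem \ref{thm-main} follows from Equation (\ref{eq-lie-algebra}) and the next statement, since $\int_S\ch_2(\Omega^1_{\PP^n})=(n+1)/2$.

\begin{thm}
\label{thm-group-schemes}
Let $S$ be a smooth complex projective surface and $G\rightarrow S$ a smooth separated commutative group scheme of finite type with connected fibers, whose generic fiber is an abelian variety. Assume that the set $\Sigma$ of points $p\in S$ with $u(p)>0$ is finite. There exist positive integers $c(p)$, $p\in\Sigma$, each determined by the germ of $G$ at $p$, such that
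\[
48\int_S\ch_2(\Lie(G))\ =\ \sum_{p\in\Sigma}c(p).
\]
\end{thm}

When $\Sigma$ is empty, this is the first of Mumford's relations \cite{mumford}. For a family of Weierstrass cubics $y^2=x^3+ax+b$, the integer $c(p)$ is the intersection multiplicity of the curves $a=0$ and $b=0$ (Example \ref{ex-weierstrass}). Theorem \ref{thm-group-schemes} is proven in sections \ref{sec-multiplicity} and \ref{sec-integrality}. The proof has three ingredients.
\begin{enumerate}
\item
The pull-back of $G$ maps to its semistable reduction, and the differential of this map has co-rank $u(p)$ at every point over $p$ (Lemma \ref{lemma-comparison}).
\item
The contribution of $p$ is a positive multiple of $-\sum Z_i^2$, where the $Z_i$ are divisors contracted to $p$. It is thus a positive rational number (Lemma \ref{lemma-positivity}).
\item
Modulo $\ZZ$, the number $c(p)/24$ is a quadratic expression in the logarithms of the eigenvalues of local monodromy operators. These eigenvalues are permuted by the Galois group of a cyclotomic field, and this bounds the denominator by $24$ (Proposition \ref{prop-integrality}).
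\end{enumerate}

Set $D:=\Delta\cap S$. Let $d$ be the degree of $D$ and $d^\vee$ its {\em class}, the number of its tangent lines through a general point of $S$. At a point $p$ with $u(p)=1$ the homology of the nearby fibers has a natural subquotient $U_p$, which is an integral local system of rank two (section \ref{sec-rank-one}). Its monodromy about a branch $\beta$ of $D$ at $p$ is conjugate to
$\left(\begin{smallmatrix}1&k_\beta\\0&1\end{smallmatrix}\right)$, with $k_\beta\geq 0$. We call $k_\beta$ the {\em width} of $\beta$.

\begin{thm}
\label{thm-noether}
Keep the assumptions of Theorem \ref{thm-main}, and assume that $u(p)\leq 1$, for all $p\in S$. Then
\[
d+d^\vee\ \leq\ 12(n+1).
\]
Equality holds, if and only if all the widths are at most $1$.
\end{thm}

\begin{defi}
\label{def-lefschetz}
The fibration $f$ is of {\em Lefschetz type}, if every point $p$ of a general plane section $D$ of $\Delta$ is of one of the following kinds.
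\begin{enumerate}
\item A smooth point of $D$ with a semistable fiber.
\item A node of $D$ with a semistable fiber of toric rank two.
\item An ordinary cusp $4a^3+27b^2=0$ of $D$, where $u(p)=1$, the toric rank is zero, and $U_p$ is isomorphic to the first homology of the family $y^2=x^3+ax+b$.
\end{enumerate}
\end{defi}

\begin{cor}
\label{cor-betti}
If $f$ is of Lefschetz type, then $D$ has exactly $24(n+1)$ cusps and $d+d^\vee=12(n+1)$. Assume, in addition, that $X$ has Picard number two. Let $h$ be the dimension of the second intersection cohomology of $S$ with coefficients in the local system $H^1(X_b,\QQ)$. Then
\[
3d\ =\ 18n+8+2b_2(X)-h.
\]
Consequently, $b_2(X)\leq 6n+14-h$, and if $d\geq 6(n+3)$, then $b_2(X)\geq 23$.
\end{cor}

Theorem \ref{thm-noether} and Corollary \ref{cor-betti} are proven in section \ref{sec-discriminant}.

Markman proved that a generic Lagrangian fibration of $K3^{[n]}$-type is bimeromorphic to a Tate-Shafarevich twist of the relative compactified Jacobian of a linear system on a $K3$ surface \cite{markman}. A twist does not change $G$. The enumerative geometry of the singular fibers is then that of the curves on the surface, and the numbers above are given by classical formulas (Example \ref{ex-classical}). The point of our results is that two of these formulas persist when no surface is available.

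The degree of $\Delta$ does depend on the deformation type. Sawon expressed it in terms of the polarization type and a characteristic number of $X$, for fibrations with good singular fibers \cite{sawon}. Fu, Wang, and Zheng restricted the Hodge bundle to a line and obtained the bounds $d\leq 12n+11$ and $b_2(X)\leq 8n+13$, for $n\geq 5$ and Picard number two, with no assumption on the singular fibers \cite{fwz-linear}. Theorem \ref{thm-noether} uses a plane in place of a line, and shows that the class of $D$ is the term needed to make such a bound sharp. The same authors proved that $b_2(X)\leq 23$ for $n\geq 10$, with equality only for the $K3^{[n]}$-type \cite{fwz-high}.

The results here fall short of extending Markman's description to all deformation types. They constrain the discriminant of any further example, but they do not determine its deformation type. We also do not know whether the hypothesis $u(p)\leq 1$ in Theorem \ref{thm-noether} can be dropped.

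Two of the techniques we use are borrowed. The computation of a local Chern class by means of a flag on a generically finite cover comes from the work of Wahl and Langer on surface singularities \cite{langer}. The use of the Galois action to bound the order of a Chern class of a flat bundle goes back to Grothendieck \cite{grothendieck}; see \cite{ekedahl-vdgeer} for the de Rham bundle of a smooth family of abelian varieties.

\section{The multiplicity of an additive fiber}
\label{sec-multiplicity}

Let $G\rightarrow S$ and $\Sigma$ be as in Theorem \ref{thm-group-schemes}, and let $n$ be the relative dimension. Set $\g:=\Lie(G)$. The exponential map $\g\rightarrow G$ is a surjective local biholomorphism. Its kernel $\Lambda$ is thus \'etale over $S$, and it is closed in $\g$, since $G$ is separated. The fiber $\Lambda_s$ is $H_1(G_s,\ZZ)$. Its {\em toric part} $\Lambda^t_s$ is the first homology of the maximal torus of $G_s$.

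Choose a curve $D\subset S$, such that $G$ is an abelian scheme over $S\setminus D$. Let $V$ be the restriction of $\Lambda$ to $S\setminus D$, and fix a polarization $\langle\bullet,\bullet\rangle$ of $V$. Every element of $\Lambda_s$ extends to a local section of $\Lambda$. Hence $\Lambda_s$ is a constant sub-local system of $V$ near $s$. It is saturated, since $\Lambda$ is closed.

\subsection{Semistable reduction}
\label{sec-reduction}
A {\em semistable reduction} of $G$ is a generically finite morphism $\rho:S'\rightarrow S$ from a smooth projective surface, such that $D':=\rho^{-1}(D)$ has simple normal crossings and the monodromy of $\rho^*V$ about each component $D'_a$ is unipotent. One exists, by the quasi-unipotence of monodromy and Kawamata's covering lemma \cite[Theorem 17]{kawamata}. It may be chosen to be a finite cover of any embedded resolution of $D$. Any two semistable reductions are dominated by a third.

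We recall three standard facts \cite[Ch. III, V.6, and VI]{faltings-chai}.

\begin{enumerate}
\item[(a)]
The abelian scheme over $S'\setminus D'$ extends uniquely to a semi-abelian scheme $G'\rightarrow S'$. At the generic point of a divisor, $G'$ is the identity component of the N\'eron model. Denote the Lie algebra of $G'$ by $\g'$, and the kernel of its exponential map by $\Lambda'$.
\item[(b)]
Let $\HH'$ be the canonical extension of the flat bundle associated to $\rho^*V$. It has a logarithmic connection with nilpotent residues. The polarization identifies the graded pieces of its Hodge filtration with $(\g')^*$ and $\g'$. The same description holds over any open subset of $S$ where $G$ is semi-abelian and $D$ is smooth.
\item[(c)]
Let $q\in D'$, and let $N_a$ be the logarithms of the monodromies about the components through $q$. The images of the $N_a$ span $(\Lambda'_q)^t\otimes\QQ$. The lattice $\Lambda'_q$ is the orthogonal complement of its toric part, and $\langle\bullet,\bullet\rangle$ induces a polarization on the abelian part of $G'_q$. The symmetric form $\langle N_ax,y\rangle$ is definite modulo $\ker(N_a)$, with a sign independent of $a$.
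\end{enumerate}

We also need the residue formula \cite{ohtsuki}, \cite[Appendix B]{esnault-viehweg}. Let $\HH$ be a vector bundle on a smooth projective surface, with a flat connection having logarithmic poles along a simple normal crossing divisor $\sum D_i$. Denote the residues by $R_i$. Then $c_1(\HH)=-\sum\tr(R_i)D_i$ and
\begin{equation}
\label{eq-residue}
2\ch_2(\HH)\ =\ \sum_i\tr(R_i^2)D_i^2\ +\ 2\sum_{i<j}\ \sum_{x\in D_i\cap D_j}\tr(R_iR_j)(x).
\end{equation}
Here and below we identify a class of top degree with its integral. Applying (\ref{eq-residue}) to $\HH'$, we get Mumford's relation
\begin{equation}
\label{eq-mumford}
\ch_2(\g')=0.
\end{equation}

\begin{lem}
\label{lemma-comparison}
The identity over $S'\setminus D'$ extends to a homomorphism $\phi:\rho^*G\rightarrow G'$. Given $q\in S'$ with image $p\in S$, the differential $d\phi_q:\g_p\rightarrow\g'_q$ is injective on $\Lambda_p$, and its kernel is the Lie algebra of the unipotent radical of $G_p$.
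\end{lem}

\begin{proof}
The fibers of $\rho^*G$ are connected. The N\'eron mapping property thus defines $\phi$ over the complement of a finite subset of $S'$. The differential $d\phi:\rho^*\g\rightarrow\g'$ extends over that subset, by Hartogs' Theorem. It maps local sections of $\rho^*\Lambda$ into $\Lambda'$, since $\Lambda'$ is closed. Hence $\phi$ extends holomorphically. The graph of the extension is the closure of the graph of a rational map, and so $\phi$ is algebraic.

Let $\gamma$ be a local section of $\rho^*\Lambda$, such that $d\phi(\gamma)$ vanishes at $q$. Then $d\phi(\gamma)$ vanishes near $q$, since $\Lambda'$ is \'etale, and so $\gamma=0$. This proves injectivity on $\Lambda_p$.

The algebraic homomorphism $\phi_q$ kills the unipotent radical of $G_p$, since its target is semi-abelian. Let $P$ be the quotient of $G_p$ by that radical. The identity component of the kernel of $P\rightarrow G'_q$ is a semi-abelian variety. Its first homology injects into $H_1(P,\ZZ)=\Lambda_p$ and is killed by $d\phi_q$. That component is thus trivial.
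\end{proof}

The proof is local on the base. It follows that the locus where $G_s$ is not an abelian variety has no isolated points. Indeed, an abelian scheme over a punctured smooth complex surface extends across the puncture. The resulting map $d\phi$ is invertible away from a point, hence everywhere. We may thus take $D$ to be precisely this locus, and we do so from now on.

\subsection{Positivity}
\label{sec-positivity}
The sheaf homomorphism $d\phi:\rho^*\g\rightarrow\g'$ is injective. Its co-kernel is a direct sum $\bigoplus_{p\in\Sigma}\C_p$, where $\C_p$ has support $\rho^{-1}(p)$, by Lemma \ref{lemma-comparison}.

\begin{defi}
The {\em multiplicity} of the fiber over $p\in\Sigma$ is
\[
c(p)\ :=\ -\frac{48}{\deg(\rho)}\ch_2(\C_p).
\]
\end{defi}

Let $\g^{(p)}$ be the kernel of $\g'\rightarrow\C_p$. It is the vector bundle which agrees with $\rho^*\g$ near $\rho^{-1}(p)$ and with $\g'$ elsewhere. Equation (\ref{eq-mumford}) yields
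\begin{equation}
\label{eq-c-via-glued-bundle}
\deg(\rho)\,c(p)=48\ch_2(\g^{(p)}).
\end{equation}
The formation of $\g^{(p)}$ commutes with further pull-back. Hence $c(p)$ is independent of $\rho$. The equality $\ch_2(\g')-\rho^*\ch_2(\g)=\sum_p\ch_2(\C_p)$ becomes
\begin{equation}
\label{eq-sum}
48\ch_2(\g)=\sum_{p\in\Sigma}c(p).
\end{equation}

\begin{lem}
\label{lemma-positivity}
The number $c(p)$ is positive and depends only on the germ of $G$ at $p$. Let $Z$ be the part of the divisor of $\det(d\phi)$ lying over $p$. If $u(p)=1$, then
\[
c(p)=-24Z^2/\deg(\rho).
\]
\end{lem}

\begin{proof}
Choose a frame of $\g$ near $p$. It determines a full flag of trivial sub-bundles $F_i$ of $\rho^*\g$ near $\rho^{-1}(p)$, and hence a rational section of the flag bundle of $\g'$. Blowing up points over $p$, we may assume that this section is regular. Denote the resulting sub-bundles of $\g'$ by $F'_i$. The map $F_i/F_{i-1}\rightarrow F'_i/F'_{i-1}$ is invertible away from $\rho^{-1}(p)$. It is thus the inclusion $\OO\rightarrow\OO(Z_i)$, for an effective divisor $Z_i$ contracted to $p$. The Snake Lemma provides a filtration of $\C_p$ with graded pieces $\OO(Z_i)/\OO$. Hence,
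\[
c(p)\ =\ -\frac{24}{\deg(\rho)}\sum_{i=1}^nZ_i^2.
\]
The right hand side is computed over a neighborhood of $p$. The intersection form is negative definite on divisors contracted to $p$. Furthermore, $\sum Z_i=Z$ does not vanish, by Lemma \ref{lemma-comparison}. Thus $c(p)>0$.

If $u(p)=1$, choose the frame so that its first $n-1$ vectors span a complement to the Lie algebra of the unipotent radical of $G_p$. Then $F_{n-1}$ is a sub-bundle of $\g'$, by Lemma \ref{lemma-comparison}. So $Z_i=0$, for $i<n$, and $Z_n=Z$.
\end{proof}

\section{Integrality of the multiplicity}
\label{sec-integrality}

Theorem \ref{thm-group-schemes} follows from Equation (\ref{eq-sum}), Lemma \ref{lemma-positivity}, and the next proposition.

\begin{prop}
\label{prop-integrality}
The multiplicity $c(p)$ is an integer.
\end{prop}

\begin{proof}
Let $\pi:\widetilde{S}\rightarrow S$ be an embedded resolution of $D$, which blows up $p$ at least once. Choose the semistable reduction to be $\rho=\pi\circ\psi$, with $\psi:S'\rightarrow\widetilde{S}$ finite, and hence flat. Let $W$ be a Zariski open neighborhood of $p$, which contains no other point of $\Sigma$, no other singular point of $D$, and no other center of $\pi$. Let $E_1,\dots,E_r$ be the components of $E:=\pi^{-1}(p)$, and let $T_i$ be the monodromy of $V$ about $E_i$.

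A {\em choice of logarithms} $\tau$ assigns, to each $i$ and each eigenvalue $\zeta$ of $T_i$, a rational number $\tau_i(\zeta)$ with $\exp(-2\pi\sqrt{-1}\,\tau_i(\zeta))=\zeta$. If $E_i$ meets $E_j$, then $T_i$ and $T_j$ commute near the point of intersection, and so have joint eigenvalues $(\zeta,\zeta')$. Set
\begin{eqnarray*}
t(\tau)&:=&\sum_i\Big(\sum_\zeta\tau_i(\zeta)\Big)E_i,\\
Q(\tau)&:=&\sum_iE_i^2\sum_\zeta\tau_i(\zeta)^2\ +\ 2\sum_{\substack{i<j\\ E_i\cap E_j\neq\emptyset}}\ \sum_{(\zeta,\zeta')}\tau_i(\zeta)\tau_j(\zeta'),
\end{eqnarray*}
where eigenvalues are repeated according to their multiplicities. Set
\[
w(\tau):=\tfrac{1}{2}\left(Q(\tau)-t(\tau)^2\right).
\]

\underline{Step 1:} We show that, for every choice of logarithms,
\begin{equation}
\label{eq-congruence}
\frac{c(p)}{24}\ \equiv\ w(\tau)\pmod{\ZZ}.
\end{equation}
Let $\HH_\tau$ be Deligne's logarithmic extension to $\pi^{-1}(W)$ of the flat bundle associated to $V$, whose residue along $E_i$ has the eigenvalues $\tau_i(\zeta)$, and whose residues along the strict transform of $D$ are nilpotent \cite[Ch. II.5]{deligne}. The bundles $\psi^*\HH_\tau$ and $\HH'$ agree over $W\setminus\{p\}$. They glue to a bundle $\HH^{(p)}$ on $S'$, with a logarithmic connection, which is equal to $\psi^*\HH_\tau$ over $W$ and to $\HH'$ over $S\setminus\{p\}$.

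Apply Equation (\ref{eq-residue}) to $\HH^{(p)}$. A term involving a component which does not lie over $p$ vanishes, being the trace of a product of commuting operators, one of which is nilpotent. The residue along a component of multiplicity $m$ in $\psi^*E_i$ is $m$ times the pull-back of the residue along $E_i$. We get
\begin{equation}
\label{eq-chern-classes-of-H-p}
c_1(\HH^{(p)})=-\psi^*t(\tau),\qquad 2\ch_2(\HH^{(p)})=\deg(\rho)\,Q(\tau).
\end{equation}

Extend the Hodge filtration to $\HH_\tau$ by saturation, and let $\G$ be the associated graded sheaf. Set $\A:=\pi^*(\g^*\oplus\g)$. The torsion free sheaves $\G$ and $\A$ agree on $\pi^{-1}(W)\setminus E$, by fact (b). Both are thus subsheaves of $\M:=\A(mE)$, for $m$ sufficiently large. The quotients are supported on $E$ and define a class
\[
\kappa\ :=\ [\M/\A]-[\M/\G]
\]
in the Grothendieck group of $\widetilde{S}$. The Hodge filtrations glue to a filtration of $\HH^{(p)}$. Its associated graded sheaf is $\psi^*\G$ over $W$, since $\psi$ is flat, and it is $(\g')^*\oplus\g'$ over $S\setminus\{p\}$. Hence,
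\[
[\HH^{(p)}]-[(\g^{(p)})^*\oplus\g^{(p)}]\ =\ \psi^*\kappa .
\]
Comparing first Chern classes, we see that $c_1(\kappa)$ is numerically equivalent to $-t(\tau)$. So $\ch_2(\kappa)=\frac{1}{2}t(\tau)^2-c_2(\kappa)$. Comparing second Chern characters, using (\ref{eq-c-via-glued-bundle}) and (\ref{eq-chern-classes-of-H-p}), and dividing by $\deg(\rho)$, we get
\[
\frac{Q(\tau)}{2}-\frac{c(p)}{24}\ =\ \frac{t(\tau)^2}{2}-c_2(\kappa).
\]
The congruence (\ref{eq-congruence}) follows, since $c_2(\kappa)$ is an integer.

\underline{Step 2:} Fix $\tau$, and let $M$ be a common multiple of the orders of all the eigenvalues of the $T_i$. Let $k$ be an integer prime to $M$. The $T_i$ are rational matrices. Hence the map $\zeta\mapsto\zeta^k$ permutes the eigenvalues of each $T_i$, as well as the joint eigenvalues of each commuting pair, and it preserves multiplicities. The formula
\[
\tau'_i(\zeta^k):=k\,\tau_i(\zeta)
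\]
thus defines a second choice of logarithms, and it satisfies $t(\tau')=k\,t(\tau)$ and $Q(\tau')=k^2Q(\tau)$. Applying (\ref{eq-congruence}) to both choices, we conclude that $(k^2-1)w(\tau)$ is an integer.

Choose $k$ so that $k\equiv 3$ modulo $16$, $k\equiv 2$ modulo $9$, and $k\equiv 2$ modulo every prime $\ell\geq 5$ which divides $M$ or the denominator of $w(\tau)$. Then $k$ is prime to $M$, and $k^2-1$ is not divisible by $16$, by $9$, or by any of these primes $\ell$. The denominator of $w(\tau)$ thus divides $24$, and $c(p)$ is an integer, by (\ref{eq-congruence}).
\end{proof}

\section{Fibers of unipotent rank one}
\label{sec-rank-one}

Keep the notation of section \ref{sec-multiplicity} and assume that $u(p)=1$. We work over a small ball about $p$. Set $F:=\rho^{-1}(p)$, with its reduced structure.

\subsection{The local system of rank two}
The co-kernel of the restriction of $d\phi$ to $F$ is a line bundle $\e$, and the image is a trivial bundle, by Lemma \ref{lemma-comparison}. The line bundle $\det(\g')$ is isomorphic to $\OO(Z)$ near $F$. Hence,
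\begin{equation}
\label{eq-degree-of-e}
\deg(\e_{|C})=Z\cdot C,
\end{equation}
for every component $C$ of $F$. Given $q\in F$, the group $E_q:=G'_q/\phi(G_p)$ is either an elliptic curve or $\Gm$. It is the quotient of $\e_q$ by the discrete subgroup $\Lambda'_q/\Lambda_p$. It is an elliptic curve, if and only if the toric part of $\Lambda'_q$ is contained in $\Lambda_p$.

The abelian part of $G_p$ is isogenous to an abelian subvariety of the abelian part of $G'_q$. Fact (c) thus shows that the radical of $\Lambda_p$ is its toric part. If the latter has rank $t$, then $\Lambda_p$ has rank $2(n-1)-t$. It follows that
\[
U_p\ :=\ \Lambda_p^\perp/(\Lambda_p^\perp\cap\Lambda_p)
\]
is an integral local system of rank two with a non-degenerate alternating form. If $E_q$ is an elliptic curve, then $\Lambda_p^\perp$ is contained in $\Lambda'_q$, and $U_p$ is identified near $q$ with a subgroup of finite index in $\Lambda'_q/\Lambda_p$.

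Denote now by $D'_a$ the components of $D'$ over the ball. Let $k_a\geq 0$ be the width of the unipotent monodromy of $U_p$ about $D'_a$, and set
\[
K:=\sum_ak_aD'_a.
\]
We claim that
\begin{equation}
\label{eq-criterion}
k_a>0\quad\Longleftrightarrow\quad\im(N_a)\not\subset\Lambda_p\otimes\QQ.
\end{equation}
The implication from left to right is clear. Conversely, if $\im(N_a)$ is not contained in $\Lambda_p\otimes\QQ$, then $N_ax\neq 0$, for some $x\in\Lambda_p^\perp$. Then $\langle N_ax,x\rangle\neq 0$, by fact (c), and so $N_ax$ does not vanish in $U_p\otimes\QQ$.

\begin{lem}
\label{lemma-twelve}
Let $C$ be a component of $F$. Then $12Z\cdot C=-K\cdot C$. If $C$ appears in $K$, then both sides vanish.
\end{lem}

\begin{proof}
Assume first that $C$ does not appear in $K$. Then $E_q$ is an elliptic curve for a general $q\in C$, by (\ref{eq-criterion}). We get a family of elliptic curves $\e_q/U_p$ over $C$. It degenerates precisely at the points $q\in C\cap D'_a$ with $k_a>0$, where its monodromy is unipotent of width $k_a$. At such a point, an integral element of $\im(N_a)$ which is not in $\Lambda_p$ spans the monodromy invariant line in $U_p\otimes\QQ$. It belongs to $\Lambda'_q$, and so it defines a local section of $\e$ which does not vanish at $q$. Thus $\e^*_{|C}$ is the canonical extension of the Hodge bundle of the family. The modular discriminant is therefore a section of $\e_{|C}^{-12}$, whose divisor is the restriction of $K$. The statement follows from (\ref{eq-degree-of-e}).

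Assume next that $C$ appears in $K$. Then $E_q\cong\Gm$, for all $q\in C$. The line bundle $\e_{|C}$ is spanned by the rank one local system $\Lambda'/\Lambda_p$, and so $Z\cdot C=0$. Let $B$ be a tubular neighborhood of $C$. The meridian of $C$ is central in $\pi_1(B\setminus D')$ and acts on $U_p$ as a non-trivial unipotent matrix. The centralizer of this matrix in $SL_2(\ZZ)$ is $\{\pm1\}\times\ZZ$. Projecting the monodromy to $\ZZ$, we obtain a class in $H^1(B\setminus D',\ZZ)$, whose value on the meridian of $D'_a$ is $k_a$, up to a sign independent of $a$. The class of $K$ in $H^2(B,\ZZ)$ thus vanishes, by the Gysin sequence. Hence $K\cdot C=0$.
\end{proof}

\begin{example}
\label{ex-weierstrass}
Assume that $U_p$ is isomorphic to the first homology of a family $y^2=x^3+ax+b$, where the functions $a$ and $b$ have an isolated common zero at $p$. We claim that $c(p)$ is the intersection multiplicity $(a\cdot b)_p$. Blowing up points over $p$, we may assume that the ideal $(a^3,b^2)$ pulls back to an invertible ideal $\OO(-Y)$. The $j$-invariant is then a morphism with polar divisor $K$, and the pull-back of $4a^3+27b^2$ has divisor $Y+K$. Hence $Y\cdot C=-K\cdot C$, for all components $C$ of $F$. Lemma \ref{lemma-twelve} and negative definiteness imply that $Y=12Z$. Now $-Y^2=\deg(\rho)\,(a^3\cdot b^2)_p$. The claim follows from Lemma \ref{lemma-positivity}.

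In particular, $c(p)=1$ at a cusp as in Definition \ref{def-lefschetz}. The family $y^2=x(x^2+sx+t)$ over the $(s,t)$-plane has multiplicity $3$ at the origin. Its discriminant has two branches, of widths $1$ and $2$.
\end{example}

\subsection{The multiplicity as a sum over branches}
\label{sec-branches}
Assume that the toric rank of $G$ is one at the general point of every component of $D$. The toric part of $\Lambda$ then has a generator $\delta$ along the general point of $D$, the {\em vanishing cycle}, which is well defined up to sign. Let $\widetilde{D}$ be the normalization of $D$, and let $\N^*\subset\g_{|\widetilde{D}}$ be the line sub-bundle generically spanned by $\delta$. Then $\delta^{\otimes 2}$ is a section of $(\N^*)^{\otimes 2}$, defined away from finitely many points. It is meromorphic, since $\delta$ extends to a local section of $\g'$ on $S'$. A branch $\beta$ of $D$ is a point of $\widetilde{D}$. Denote by $2\nu_\beta$ the order of the pole of $\delta^{\otimes 2}$ at $\beta$.

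If $\beta$ is centered at a point $s$ with $u(s)=0$, then $\delta$ belongs to $\Lambda_s$, by fact (c). It is thus a local section of $\g$ which does not vanish at $s$, and $\nu_\beta=0$.

\begin{prop}
\label{prop-branches}
Assume that $u(p)=1$, and let $\beta$ run through the branches of $D$ at $p$. If $k_\beta=0$, then $\nu_\beta=0$. If $k_\beta>0$, then $\nu_\beta>0$. Furthermore,
\[
c(p)\ =\ 2\sum_\beta k_\beta\nu_\beta .
\]
\end{prop}

\begin{proof}
If $k_\beta=0$, then $\delta$ belongs to $\Lambda_p$, by (\ref{eq-criterion}), and so $\nu_\beta=0$ as above.

Assume that $k_\beta>0$. Let $D'_a$ be a component which maps onto $\beta$. It is a disc meeting $F$ at one point $q$. Let $f_a$ be its degree over $\beta$, and let $m_a$ be the ramification index of $\rho$ along it. Then $k_a=m_ak_\beta$, and the sum of $m_af_a$ over all such components is $\deg(\rho)$. The co-kernel of the restriction of $d\phi$ to $D'_a$ is a cyclic module of length $Z\cdot D'_a>0$, by Lemma \ref{lemma-comparison}. The cycle $\delta$ belongs to $\Lambda'_q$, but not to $\Lambda_p$. Its image in $\e_q$ thus does not vanish, and so $\delta$ generates this co-kernel. Consequently, $\delta$ has a pole of order exactly $Z\cdot D'_a$ at $q$, when viewed as a section of $\rho^*\g$ over $D'_a$. We get
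\[
Z\cdot D'_a=f_a\nu_\beta .
\]

The components of $K$ contained in $F$ are orthogonal to $Z$, by Lemma \ref{lemma-twelve}. The same lemma yields
\[
-12Z^2\ =\ K\cdot Z\ =\ \sum_\beta\ \sum_{a\ {\rm over}\ \beta}m_ak_\beta f_a\nu_\beta\ =\ \deg(\rho)\sum_\beta k_\beta\nu_\beta .
\]
The formula for $c(p)$ now follows from Lemma \ref{lemma-positivity}.
\end{proof}

\section{The degree and the class of the discriminant}
\label{sec-discriminant}

We return to a Lagrangian fibration $f:X\rightarrow\PP^n$, which is semistable in co-dimension one. The following lemma is well known, and we include its short proof.

\begin{lem}
\label{lemma-conormal}
Let $b$ be a general point of a component of $\Delta$. Then $G_b$ has toric rank one, and the isomorphism (\ref{eq-lie-algebra}) maps the Lie algebra of its maximal torus onto the co-normal line of $\Delta$.
\end{lem}

\begin{proof}
Extend an element of $\Lambda_b^t$ to a local section $\delta$ of $\Lambda\subset\Omega^1_{\PP^n}$. The vector field $\sigma^{-1}(f^*\delta)$ generates an action of $\Gm$ on the fiber of $f$ over each nearby point of $\Delta$. This action has a fixed point, since the fiber is projective. Hence the zero locus of the $1$-form $f^*\delta$ contains an irreducible analytic subset which maps onto a neighborhood of $b$ in $\Delta$. The map is generically submersive, and so $\delta$ annihilates the tangent spaces of $\Delta$. The Lie algebra of the torus is thus contained in the co-normal line. It does not vanish, since $G_b$ is semi-abelian and is not abelian.
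\end{proof}

\begin{proof} (of Theorem \ref{thm-noether}).
The results of section \ref{sec-branches} apply to the restriction of $G$ to $S$, by Lemma \ref{lemma-conormal}. The Gauss map of $\Delta$ restricts to a morphism $\gamma:\widetilde{D}\rightarrow(\PP^n)^*$, and $\N^*$ is the bundle of co-normal lines of the hyperplanes $\gamma(x)$. Hence,
\[
\N\ \cong\ \OO_{\PP^n}(1)_{|\widetilde{D}}\otimes\gamma^*\OO_{(\PP^n)^*}(1).
\]
None of these hyperplanes contains $S$. This is clear if $n=2$. If $n\geq 3$, the pairs $(x,H)$ in the co-normal variety of $\Delta$ form a family of dimension $n-1$, while the planes $S$ with $x\in S\subset H$ have co-dimension $n$ in the Grassmannian. The Gauss map of the plane curve $D$ is thus the composition of $\gamma$ with a linear projection, which is regular along the image of $\gamma$. It follows that $\deg(\N)=d+d^\vee$.

Counting the poles of $\delta^{\otimes 2}$, we get
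\[
d+d^\vee\ =\ \sum_\beta\nu_\beta ,
\]
where $\beta$ runs through the branches of $D$ at the points with additive fibers. On the other hand, Theorem \ref{thm-main} and Proposition \ref{prop-branches} yield
\[
12(n+1)\ =\ \sum_\beta k_\beta\nu_\beta .
\]
The difference is the sum of $(k_\beta-1)\nu_\beta$ over the branches of positive width, and $\nu_\beta>0$ for each of these. Both statements follow.
\end{proof}

\begin{proof} (of Corollary \ref{cor-betti}).
Each cusp has multiplicity $1$, by Example \ref{ex-weierstrass}, and its branch has width $1$. The first two statements thus follow from Theorems \ref{thm-main} and \ref{thm-noether}.

\underline{Step 1:} The polarization identifies the local system $H^1(X_b,\QQ)$ with $V_\QQ$. We compute the Euler characteristic $\chi$ of $IH^*(S,V_\QQ)$ from the stalks of the intersection complex. The stalk has Euler characteristic $2n$ away from $D$, and $2n-1$ at a smooth point of $D$. At a node it is computed by the complex $V_\QQ\rightarrow\im(N_1)\oplus\im(N_2)$. The map is surjective, since the two vanishing cycles are linearly independent, and so the Euler characteristic is $2n-2$.

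Near a cusp $p$ the local system $V_\QQ$ is the direct sum of a constant one of rank $2n-2$ and $U_p\otimes\QQ$. The link of $p$ is Seifert fibered, with the trefoil as a regular fiber, and the monodromy of $U_p$ along a regular fiber is $-1$. The second summand thus contributes nothing, and the Euler characteristic is again $2n-2$.

Let $\kappa$ be the number of cusps. Adding the above contributions, we get
$\chi=6n-\chi(\widetilde{D})-\kappa$. The Hurwitz formula, for the projection of $D$ from a general point, reads $\chi(\widetilde{D})=2d-d^\vee-\kappa$. Hence,
\begin{equation}
\label{eq-euler}
\chi\ =\ 6n-2d+d^\vee\ =\ 18n+12-3d.
\end{equation}

\underline{Step 2:} We claim that $IH^1(\PP^n,V_\QQ)$ has dimension $b_2(X)-2$ (compare \cite[Lemma 2.5]{fwz-high}). The Decomposition Theorem expresses the Hodge structure $H^2(X,\QQ)$ as the direct sum of this space and three others: $H^2(\PP^n,\QQ)$, the image of the restriction to a smooth fiber, and a space spanned by classes of vertical divisors. These three are of type $(1,1)$, the second because the fibers are Lagrangian, and the first two do not vanish. Their total dimension is thus $2$, since $X$ has Picard number two. The claim follows.

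The space $IH^0(\PP^n,V_\QQ)$ vanishes, being a direct summand of $H^1(X,\QQ)$. Restriction to $S$ is an isomorphism on $IH^0$ and on $IH^1$, by the Lefschetz Hyperplane Theorem. Poincar\'e duality now gives $\chi=h-2(b_2(X)-2)$. Comparing with (\ref{eq-euler}), we obtain
\[
3d=18n+8+2b_2(X)-h.
\]

\underline{Step 3:} If $d\geq 6(n+3)$, then the last equality gives $2b_2(X)\geq 46+h$. The space $IH^1(S,V_\QQ)$ injects into the first intersection cohomology of a general line. The latter has dimension $d-4n$, by an Euler characteristic count, as in \cite{fwz-linear}. Substituting the inequality $d\geq 4n+b_2(X)-2$, we get $b_2(X)\leq 6n+14-h$.
\end{proof}

\begin{example}
\label{ex-classical}
We compare the formulas with the three families of fibrations associated to the hyperplane sections of a smooth variety $Y\subset(\PP^n)^*$. Here $d$ is the degree of the dual variety of $Y$, and $d^\vee$ is the degree of the dual variety of a general hyperplane section of $Y$. For a surface with a trivial canonical bundle these are $c_2(Y)+3\deg(Y)$ and $3\deg(Y)$. The last column is the value of $h$ given by the formula of Corollary \ref{cor-betti}.

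\begin{center}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
$Y$ & type of $X$ & $d$ & $d^\vee$ & $b_2(X)$ & $h$\\
\hline
$K3$ surface of degree $2n-2$ & $K3^{[n]}$ & $6n+18$ & $6n-6$ & $23$ & $0$\\
\hline
abelian surface of degree $2n+2$ & generalized Kummer & $6n+6$ & $6n+6$ & $7$ & $4$\\
\hline
cubic fourfold ($n=5$) & O'Grady's tenfold & $48$ & $24$ & $24$ & $2$\\
\hline
\end{tabular}
\end{center}

\noindent
In each row $d+d^\vee=12(n+1)$.
\end{example}

\end{document}
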